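\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Div}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Linear lower bounds for scattering resonances in a strip\\ and applications to several convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For three or more strictly convex obstacles, the known lower bounds on the number of scattering resonances of modulus less than $r$ in a fixed strip are sublinear in $r$. We prove a linear bound, along a sequence of radii, for the Dirichlet problem in odd dimension. It holds for any three smooth strictly convex bodies in almost every non-eclipsing position. It also holds for a residual set of configurations of any number of bodies, with eclipses allowed. The strip is explicit: any strip wider than the first string of resonances of two of the bodies will do. The proof compares power sums over the resonances by giving the position of the obstacles an imaginary part.
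\end{abstract}

\noindent\textbf{MSC:} primary 35P25; secondary 35B34, 81U24.\\
\textbf{Keywords:} scattering resonances, convex obstacles, modified Lax--Phillips conjecture, complex deformation, harmonic measure.

\section{Introduction}

Let $n\ge3$ be odd. An \emph{obstacle} is a compact set $\cO\subset\R^n$ with connected complement, which is the closure of an open set with $C^\infty$ boundary. The resolvent $(-\Delta_\cO-\lambda^2)^{-1}$ of the Dirichlet Laplacian on $\R^n\setminus\cO$ continues meromorphically from $\Im\lambda>0$ to the complex plane. Its poles are the \emph{resonances}. We write $\Res(\cO)$ for the set of resonances, repeated according to multiplicity, and consider the counting function
\[
N_\cO(\alpha,r):=\#\{\zeta\in\Res(\cO):\ \Im\zeta>-\alpha,\ |\zeta|<r\}.
\]
Throughout, a \emph{convex body} is a convex obstacle whose principal curvatures are everywhere positive.

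If $\cO$ is non-trapping, then $N_\cO(\alpha,\cdot)$ is bounded for every $\alpha$. If $\cO$ consists of two convex bodies, Ikawa \cite{Ik83} and G\'erard \cite{Ge} showed that the resonances in a strip lie close to a lattice. Hence
\begin{equation}\label{eq:linear}
\limsup_{r\to\infty}\frac{N_\cO(\alpha,r)}{r}>0
\end{equation}
as soon as the strip contains the first row of this lattice. For three or more convex bodies $K_1,\dots,K_L$ one usually imposes the no-eclipse condition
\begin{equation}\label{eq:noeclipse}
K_l\cap\conv(K_i\cup K_j)=\emptyset\quad\text{for all distinct } i,j,l.
\end{equation}
The trapped set is then a fractal of dimension $2\delta+1$ with $\delta>0$. Nonnenmacher, Sj\"ostrand and Zworski \cite{NSZ} proved that $N_\cO(\alpha,r)=O(r^{1+\delta+\varepsilon})$, and Lu, Sridhar and Zworski \cite{LSZ} predicted that the exponent $1+\delta$ is attained.

Much less is known from below. Ikawa's modified Lax--Phillips conjecture \cite{Ik90a} asks only for infinitely many resonances in some strip. For the Dirichlet problem under \eqref{eq:noeclipse}, it was proved for small balls by Ikawa \cite{Ik90b}, for small convex bodies by Stoyanov \cite{Sto}, and for real analytic boundaries by Chaubet and Petkov \cite{CP}. Theorem 3 of \cite{CP} also shows that for each $\varepsilon>0$ there is $\alpha$ with $N_\cO(\alpha,r)\ne O(r^{1-\varepsilon})$. The width $\alpha$ is of order $1/\varepsilon$, as in the earlier bound of Petkov \cite{Pe02} for the Neumann problem. For smooth boundaries, Petkov \cite{Pe26} obtains lower bounds under a separation condition on the lengths of periodic rays. These arguments test the wave trace against long periodic rays, and they stop short of the exponent $1$. The same loss occurs for other hyperbolic systems \cite{GZ,JZ,Sch}. Thus it has been an open problem whether three convex bodies produce as many resonances in a strip as two bodies do, that is, whether \eqref{eq:linear} holds for some $\alpha$.

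We answer this question positively for three arbitrary convex bodies in almost every position satisfying \eqref{eq:noeclipse} (Corollary \ref{cor:three}), and for generic configurations of any number of bodies (Corollary \ref{cor:generic}). Both statements follow from the fact that the first string of resonances of two bodies survives the addition of other obstacles, for almost every value of one real parameter (Theorems \ref{thm:translate} and \ref{thm:deform}). We assume neither analyticity, nor smallness, nor any property of the length spectrum.

Section \ref{sec:main} states the two theorems and gives examples. Section \ref{sec:appl} applies them to several convex bodies. Sections \ref{sec:proofs} and \ref{sec:proofs2} contain the proofs.

\section{Linear lower bounds for the counting function}\label{sec:main}

\subsection{Main results}

A \emph{bouncing ray} of $\cO$ is a segment $\Sigma$ which meets $\cO$ exactly at its two endpoints, is orthogonal to $\partial\cO$ there, and is such that $\cO$ has positive principal curvatures at both endpoints. The union of two disjoint convex bodies has exactly one bouncing ray, the shortest segment joining them.

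Let $d$ be the length of $\Sigma$. The linearized Poincar\'e map of the corresponding orbit of period $2d$ has eigenvalues $\nu_l^{\pm1}$, with $1<\nu_1\le\dots\le\nu_{n-1}$. They are continuous functions of $d$ and of the second fundamental forms at the endpoints. We set
\begin{equation}\label{eq:gamma}
\gamma:=\frac1{4d}\sum_{l=1}^{n-1}\log\nu_l,\qquad
\gamma^*:=\min\Big\{\gamma+\frac{\log\nu_1}{2d},\ \sqrt{(1+\gamma)^2+\pi^2/d^2}-1\Big\}>\gamma .
\end{equation}
The number $\gamma$ is the depth of the first string of resonances of two convex bodies. The number $\gamma^*$ plays only a technical role.

We begin with rigid translations.

\begin{theorem}\label{thm:translate}
Let $e$ be a unit vector and let $B_0,\dots,B_L$ be obstacles such that
\[
\max_{x\in B_{j-1}}x\cdot e<\min_{x\in B_j}x\cdot e,\qquad 1\le j\le L.
\]
Suppose that one of them is the union of two disjoint convex bodies, with constant $\gamma$ given by \eqref{eq:gamma}, and that the others are non-trapping. Then, for almost every $y>0$, the obstacle
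\[
\cO_y=\bigcup_{j=0}^L\,(B_j+jye)
\]
satisfies \eqref{eq:linear} for every $\alpha>\gamma$.
\end{theorem}

If small smooth deformations are allowed, nothing needs to be assumed about the obstacle away from a single ray. Let $\Psi$ be the class of smooth convex functions $\psi:\R^n\to\R$ whose derivatives of each order $\ge2$ are bounded. For $\psi\in\Psi$ and $y\ge0$, the map
\begin{equation}\label{eq:Phi}
\Phi_y(x):=x+y\nabla\psi(x)
\end{equation}
is a Lipschitz diffeomorphism of $\R^n$ which does not decrease distances.

\begin{theorem}\label{thm:deform}
Let $\cO$ be any obstacle with a bouncing ray $\Sigma$. There exist $y_0>0$ and $\psi\in\Psi$, vanishing near $\Sigma$, with the following property. For every $\alpha\in(\gamma,\gamma^*)$ and almost every $y\in(0,y_0)$, the obstacle $\cO_y=\Phi_y(\cO)$ satisfies
\begin{equation}\label{eq:quant}
\limsup_{r\to\infty}\frac{N_{\cO_y}(\alpha,r)}{r}\ge c_n(\alpha,\gamma,d),
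\end{equation}
where $c_n$ is the positive continuous function given in \eqref{eq:constant}. In particular, for almost every $y\in(0,y_0)$, \eqref{eq:linear} holds for every $\alpha>\gamma$.
\end{theorem}

\begin{remark}
Both theorems include the case of two convex bodies. In this generality, therefore, neither the order $r$ nor the threshold $\gamma$ can be improved. We do not prove \eqref{eq:linear} for every value of $y$, and we do not obtain a lower limit in place of the upper limit. The exponent $1+\delta$ of \cite{LSZ} is not reached.
\end{remark}

Here is an informal description of the argument. Let $k$ be large and let $m$ be a large multiple of $\log k$. The power sum
\begin{equation}\label{eq:powersum}
\sum_{\zeta\in\Res(\cO_y)}(k+i-\zeta)^{-m}
\end{equation}
is small unless some resonance is close to $k+i$. We realize it as the boundary value of a holomorphic function of $y$, defined for $\Im y\ge0$ and bounded by a power of $k$. Since $\psi$ is convex, a positive imaginary part of $y$ acts as an absorbing medium. It suppresses the interaction between the bouncing ray and the rest of the obstacle. For $\Im y>0$ the function is therefore close to the power sum of two convex bodies, which has modulus about $(1+\gamma)^{-m}$. By subharmonicity it cannot be much smaller than this on nearly all of a real interval. No sum over long periodic rays has to be estimated.

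The ingredients have well known antecedents. Detecting poles by power sums goes back to Tur\'an \cite{Tu}. Subharmonicity in a parameter was used by Herman \cite{He} for Lyapunov exponents, and by Christiansen \cite{Ch} for the generic number of resonances of potentials in large discs. Analytic dependence on positions by means of a distortion is in the spirit of Hunziker \cite{Hu}, and our weighted estimate is of Agmon's type \cite{Ag}.

\subsection{Examples}

\begin{example}\label{ex:balls}
Take two unit balls in $\R^3$ whose centres are at distance $R>2$. Then $d=R-2$ and $\nu_1=\nu_2=e^{2\vartheta}$ with $\cosh\vartheta=R-1$, so that
\[
\gamma=\frac{\operatorname{arccosh}(R-1)}{R-2}.
\]
Add a third ball, of any radius, which is separated from the first two by a plane. By Theorem \ref{thm:translate}, for almost every distance from this ball to the plane, the three balls satisfy \eqref{eq:linear} for all $\alpha>\gamma$.
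\end{example}

\begin{example}
Place $L+2$ unit balls along a line in $\R^3$, with centres at $-R,0,y,2y,\dots,Ly$, where $R>2$ and $L\ge1$. Condition \eqref{eq:noeclipse} fails. Theorem \ref{thm:translate} still gives \eqref{eq:linear} for almost every $y>2$, with the same $\gamma$ as in Example \ref{ex:balls}.
\end{example}

\section{Application to several convex obstacles}\label{sec:appl}

\subsection{Three bodies of prescribed shape}

\begin{cor}\label{cor:three}
Let $K_1,K_2,K_3$ be convex bodies with $K_1\cap K_2=\emptyset$, and let $\gamma$ be the constant \eqref{eq:gamma} of $K_1\cup K_2$. For almost every $x\in\R^n$ such that $K_3+x$ does not meet $\conv(K_1\cup K_2)$, the obstacle $K_1\cup K_2\cup(K_3+x)$ satisfies \eqref{eq:linear} for every $\alpha>\gamma$.
\end{cor}

In particular, the modified Lax--Phillips conjecture holds for any three $C^\infty$ convex bodies in almost every position satisfying \eqref{eq:noeclipse}.

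\subsection{Any number of bodies}

Let $\mathcal X_L$ be the set of $L$-tuples of pairwise disjoint convex bodies, $L\ge2$. Support functions identify $\mathcal X_L$ with an open subset of $C^\infty(S^{n-1})^L$, so it is a Baire space. Every element of $\mathcal X_L$ has a bouncing ray, since the shortest segment joining a closest pair of bodies cannot meet a third one.

\begin{cor}\label{cor:generic}
There is a residual subset of $\mathcal X_L$ on which \eqref{eq:linear} holds for every $\alpha>\gamma_{\min}$, where $\gamma_{\min}$ is the least value of $\gamma$ over the bouncing rays of the configuration.
\end{cor}

The configurations satisfying \eqref{eq:noeclipse} form an open subset of $\mathcal X_L$, so the conclusion is also generic among them.

\section{Proofs for Section \ref{sec:main}}\label{sec:proofs}

\subsection{Results from the literature}

We use four known facts.

\medskip\noindent
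\textbf{(F1)} The resonances of an obstacle lie in $\Im\zeta<0$, and $O(r^n)$ of them have modulus at most $r$ (Melrose \cite{Me84}; see \cite[Chapter 4]{DZ}).

\medskip\noindent
\textbf{(F2)} For $h\in C_c^\infty((0,\infty))$, put $\hat h(\zeta)=\int_0^\infty h(t)e^{-i\zeta t}dt$. The Poisson formula \cite{Me82,SZ} states that
\[
2\tr\int_0^\infty h(t)\big(\cos(t\sqrt{-\Delta_\cO})\oplus0-\cos(t\sqrt{-\Delta_{\R^n}})\big)\,dt=\sum_{\zeta\in\Res(\cO)}\hat h(\zeta).
\]

\medskip\noindent
\textbf{(F3)} Let $A$ be the union of two disjoint convex bodies, and let $\gamma<\alpha<\gamma+(2d)^{-1}\log\nu_1$. With finitely many exceptions, the resonances of $A$ in $\Im\zeta\ge-\alpha$ are simple and form a sequence
\[
\zeta_j=\pi j/d-i\gamma+O(|j|^{-1/2}),\qquad j\in\mathbb Z,\ |j|\ge j_0.
\]
This is due to Ikawa \cite{Ik83} and G\'erard \cite{Ge}; see also \cite[Theorem 1]{Ia}.

\medskip\noindent
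\textbf{(F4)} A non-trapping obstacle, for instance a convex body, has finitely many resonances in each strip $\Im\zeta\ge-\alpha$ (see \cite[Section 1.1]{Ia} and the references there).

\subsection{Complex deformations}

Fix $\psi\in\Psi$ and let $H=\nabla^2\psi\ge0$. We let $y=a+ib$ vary in the rectangle
\[
Y=\{0\le a\le1,\ 0\le b\le b_0\},
\]
where $b_0>0$ is small and depends only on $\psi$. Put $J_y=\det(I+yH)$ and $G=(I+yH)^{-2}$. Diagonalizing $H$ shows that $1\le|J_y|\le C$ and that
\begin{equation}\label{eq:G}
\Re(G\xi\cdot\bar\xi)\ge c|\xi|^2,\qquad \Im(G\xi\cdot\bar\xi)\le-c\,b\,H\xi\cdot\bar\xi,\qquad \xi\in\mathbb C^n.
\end{equation}

Let $k$ be a large parameter, $\lambda_k=k+i$ and $D=\{|x|<k\}$. A \emph{configuration} is a pair $X=(S,w)$, where $S$ is a fixed obstacle or the empty set, and $w\ge0$ is a bounded function which may depend on $k$. We consider the Dirichlet realization on $D\setminus S$ of
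\[
P=-J_y^{-1}\Div(J_yG\nabla\,\cdot\,)-iw,
\]
and we write $R_X(\lambda)=(P-\lambda^2)^{-1}$. Using restriction and extension by zero, we regard $R_X(\lambda)$ as an operator on $L^2(D)$. If $y$ is real and $w=0$, then $P$ is the pull-back by $\Phi_y$ of the Dirichlet Laplacian on $\Phi_y(D)\setminus\Phi_y(S)$. Norms without a subscript are $L^2$ norms, and $O(k^{-\infty})$ means $O(k^{-p})$ for every $p$.

\begin{lemma}\label{lem:resolvent}
If $b_0$ is small enough, the following statements hold for large $k$.
\begin{enumerate}
\item[(i)] For $y\in Y$ and $|\lambda-\lambda_k|\le3/4$, the operator $R_X(\lambda)$ exists and is holomorphic in $(\lambda,y)$. Moreover $\|R_X(\lambda)f\|_{H^1}\le C\|f\|$, uniformly in $k,\lambda,y$.
\item[(ii)] Fix $y\in Y$ with $b>0$, and fix $C_0>0$. Let $\theta$ be a bounded real Lipschitz function with $(\nabla\theta\cdot\xi)^2\le C_0k^{1/2}H\xi\cdot\xi$ for all $\xi\in\R^n$. Then $\|e^\theta R_X(\lambda)f\|\le C\|e^\theta f\|$ for $|\lambda-\lambda_k|\le3/4$.
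\item[(iii)] Fix $y\in Y$ with $b>0$, and fix $\rho>0$. Let $\varphi$ be a Lipschitz function such that $H\ge cI$ on $\{\varphi\ge-1\}$, and let $w=k^{3/2}\one_{\{\varphi<0\}}$. Then $R_X(\lambda)$ exists on the whole disc $|\lambda-\lambda_k|\le\rho$, and $\|R_X(\lambda)f\|_{H^1}\le C\|f\|$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_k+O(1)$, let $u\in H_0^1(D\setminus S)$ satisfy $(P-\lambda^2)u=f$, and put $d\mu=J_a\,dx$. For $v\in H^1_0(D\setminus S)$, integration by parts gives
\begin{equation}\label{eq:weak}
\int f\bar v\,d\mu=\int\Big[G\nabla u\cdot\nabla\bar v+\big(\beta\cdot\nabla u-(\lambda^2+iw)u\big)\bar v\Big]d\mu,
\end{equation}
where $\beta=(J_y/J_a)\,G\nabla(J_a/J_y)$ satisfies $|\beta|\le Cb$.

Take $\theta=0$ in cases (i) and (iii). Put $U=e^\theta u$, $F=e^\theta f$ and $Q=\int H\nabla U\cdot\nabla\bar U\,d\mu$. The choice $v=e^\theta U$ in \eqref{eq:weak} yields
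\begin{equation}\label{eq:energy}
\int F\bar U\,d\mu=\int\big[G\nabla U\cdot\nabla\bar U-(\lambda^2+iw)|U|^2\big]d\mu+\mathcal E,
\end{equation}
with
\[
\mathcal E=\int\Big[(\beta\cdot\nabla U)\bar U+G\nabla\theta\cdot(\bar U\nabla U-U\nabla\bar U)-(G\nabla\theta+\beta)\cdot\nabla\theta\,|U|^2\Big]d\mu .
\]
Since $G$ is a bounded function of $H$, we have $|G\nabla\theta\cdot\xi|^2\le Ck^{1/2}H\xi\cdot\bar\xi$ for $\xi\in\mathbb C^n$. Also $|\nabla\theta|\le Ck^{1/4}$. Hence
\[
|\mathcal E|\le Cb\|\nabla U\|\|U\|+O\big(k^{1/4}Q^{1/2}\|U\|+k^{1/2}\|U\|^2\big),
\]
and the $O$-term is absent when $\theta=0$. By \eqref{eq:G}, the real part of \eqref{eq:energy} gives
\begin{equation}\label{eq:grad}
\|\nabla U\|\le C(k\|U\|+\|F\|).
\end{equation}
We now take the imaginary part. In case (ii), where $b>0$ is fixed, we bound the term $O(k^{1/4}Q^{1/2}\|U\|)$ by $cbQ/2+O(k^{1/2})\|U\|^2$. Using \eqref{eq:grad}, we obtain
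\begin{equation}\label{eq:imag}
\frac{cb}2\,Q+\int\big(w+\Im(\lambda^2)\big)|U|^2d\mu\le(C'b+o(1))\,k\|U\|^2+C\|F\|\|U\|.
\end{equation}
Here $C'$ depends only on $\psi$, and the $o(1)$ is absent when $\theta=0$. We choose $b_0$ so that $C'b_0\le1/6$.

If $|\lambda-\lambda_k|\le3/4$, then $\Im(\lambda^2)\ge k/3$. Since $J_a\ge1$, \eqref{eq:imag} gives $\|U\|\le Ck^{-1}\|F\|$, and \eqref{eq:grad} gives $\|U\|_{H^1}\le C\|F\|$. The operator $P-\lambda^2:H_0^1\to H^{-1}$ is Fredholm of index zero and holomorphic in $(\lambda,y)$. We have just seen that it is injective. This proves (i) and (ii).

In case (iii) we have $\Im(\lambda^2)\ge-Ck$, so \eqref{eq:imag} gives
\[
Q+k^{3/2}\|\one_{\{\varphi<0\}}u\|^2\le C(k\|u\|^2+\|f\|\|u\|).
\]
Let $\chi$ be a Lipschitz cutoff, equal to $1$ on $\{\varphi\ge0\}$ and to $0$ on $\{\varphi\le-1\}$. We take the real part of \eqref{eq:weak} with $v=\chi^2u$. Since $H\ge cI$ on the support of $\chi$, this gives
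\[
k^2\|\chi u\|^2\le C(Q+\|u\|^2+\|f\|\|u\|).
\]
Together, the last two inequalities imply $k^{3/2}\|u\|^2\le C(k\|u\|^2+\|f\|\|u\|)$. Thus $\|u\|\le Ck^{-3/2}\|f\|$, and we conclude as before.
\end{proof}

Call a continuous function $\varphi:\R^n\to\R$ \emph{separating} if, on the set $\{0\le\varphi\le1\}$, it is smooth, its first and second derivatives are bounded, and $(\nabla\varphi\cdot\xi)^2\le CH\xi\cdot\xi$ for all $\xi\in\R^n$. The next lemma says that, for non-real $y$, changes made on opposite sides of this set do not interact.

\begin{lemma}\label{lem:decouple}
Fix $y\in Y$ with $b>0$, and let $\varphi$ be separating. Let $X_{ij}$, $i,j\in\{0,1\}$, be configurations such that $X_{i0}$ and $X_{i1}$ agree on $\{\varphi<1\}$, while $X_{0j}$ and $X_{1j}$ agree on $\{\varphi>0\}$. Then, uniformly for $|\lambda-\lambda_k|\le3/4$,
\[
\Big\|\sum_{i,j}(-1)^{i+j}R_{X_{ij}}(\lambda)\Big\|_{L^2\to L^2}=O(k^{-\infty}).
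\]
\end{lemma}

\begin{proof}
Suppose that $X=(S,w)$ and $X'$ agree on $\{\varphi<1\}$, and let $v=(R_X-R_{X'})f$. Let $\chi$ be a smooth function of $\varphi$, equal to $1$ for $\varphi\le3/4$ and to $0$ for $\varphi\ge7/8$. Then $\chi v\in H_0^1(D\setminus S)$, and
\[
(P-\lambda^2)(\chi v)=[P,\chi]v,
\]
where $P$ is the operator of $X$. The right-hand side is supported in $\{\varphi\ge3/4\}$. Its norm is at most $C\|f\|$ by Lemma \ref{lem:resolvent}(i). We apply Lemma \ref{lem:resolvent}(ii) with
\[
\theta=-k^{1/4}\min\{(\varphi-1/2)_+,\,1/4\}
\]
and obtain $\|\one_{\{\varphi\le1/2\}}v\|\le Ce^{-k^{1/4}/4}\|f\|$. Pairing $X_{i0}$ with $X_{i1}$, we see that the alternating sum multiplied on the left by $\one_{\{\varphi\le1/2\}}$ is $O(k^{-\infty})$. The function $1-\varphi$ is also separating, so pairing $X_{0j}$ with $X_{1j}$ gives the same bound on $\{\varphi\ge1/2\}$.
\end{proof}

\subsection{Traces and power sums}

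For $l\ge1$ we define
\[
F_l^X(\lambda):=\frac{(-1)^l}{(l-1)!}\,\partial_\lambda^{l-1}\big(2\lambda R_X(\lambda)\big).
\]
On an eigenfunction of $P$ with eigenvalue $\tau^2$, this operator is multiplication by $(\lambda-\tau)^{-l}+(\lambda+\tau)^{-l}$. Fix $M>0$, put $m=\lceil M\log k\rceil$, and set
\[
T_X(y):=\tr F_m^X(\lambda_k),\qquad \Theta_S(y):=T_{(S,0)}(y)-T_{(\emptyset,0)}(y).
\]

\begin{lemma}\label{lem:trace}
For large $k$, the function $T_X$ is well defined and holomorphic near $Y$. Moreover:
\begin{enumerate}
\item[(i)] $|T_X(y)|\le Ck^{6n}2^m$, uniformly on $Y$.
\item[(ii)] In the situation of Lemma \ref{lem:resolvent}(iii), $|T_X(y)|\le Ck^{6n}\rho^{-m}$.
\item[(iii)] In the situation of Lemma \ref{lem:decouple}, $\sum_{i,j}(-1)^{i+j}T_{X_{ij}}(y)=O(k^{-\infty})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $j$-th Dirichlet eigenvalue of $D$ is at least $ck^{-2}j^{2/n}$. So wherever $R_X:L^2\to H_0^1(D)$ is bounded by a constant, its singular values on $L^2$ satisfy $s_j(R_X)\le Ckj^{-1/n}$. Since $\partial_\lambda R_X=2\lambda R_X^2$, the operator $F^X_{4n}$ is a fixed linear combination of the operators $\lambda^{2l-4n}R_X^l$ with $2n\le l\le4n$. Hence
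\begin{equation}\label{eq:sing}
s_j\big(F_{4n}^X(\lambda)\big)\le Ck^{6n}j^{-2}.
\end{equation}
Thus $F^X_{4n}$ is holomorphic in operator norm and locally bounded in trace norm, so it is holomorphic with values in the trace class. For $m\ge4n$,
\[
T_X(y)=(-1)^m\frac{(4n-1)!}{(m-1)!}\,\partial_\lambda^{m-4n}\tr F^X_{4n}(\lambda)\Big|_{\lambda=\lambda_k}.
\]
Since $(4n-1)!\,(m-4n)!\le(m-1)!$, Cauchy's inequality on a disc of radius $\rho$ on which $R_X$ exists gives
\begin{equation}\label{eq:cauchy}
|T_X(y)|\le\rho^{4n-m}\max_{|\lambda-\lambda_k|=\rho}|\tr F_{4n}^X(\lambda)|.
\end{equation}
This proves (ii), and also (i) on taking $\rho=1/2$.

For (iii), let $Z(\lambda)=\sum(-1)^{i+j}F_{4n}^{X_{ij}}(\lambda)$. By Lemma \ref{lem:decouple} and Cauchy's inequality, $\|Z(\lambda)\|\le\varepsilon_k$ for $|\lambda-\lambda_k|\le1/2$, where $\varepsilon_k=O(k^{-\infty})$. The operator $Z$ also satisfies \eqref{eq:sing}. Therefore
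\[
|\tr Z|\le\sum_{j\ge1}\min(\varepsilon_k,Ck^{6n}j^{-2})\le Ck^{3n}\varepsilon_k^{1/2}.
\]
We apply \eqref{eq:cauchy} to the alternating sum with $\rho=1/2$, and note that $2^m$ is bounded by a power of $k$.
\end{proof}

For real $y$ we recover the power sum \eqref{eq:powersum}.

\begin{lemma}\label{lem:expansion}
Fix $y\in[0,1]$, $\alpha>0$ and an obstacle $S$. As $k\to\infty$,
\[
\Theta_S(y)=\sum_{\substack{\zeta\in\Res(\Phi_y(S))\\ |\lambda_k-\zeta|<1+\alpha}}(\lambda_k-\zeta)^{-m}+O\big(k^n(1+\alpha)^{-m}\big).
\]
The implied constant may depend on $y$.
\end{lemma}

\begin{proof}
Let $h(t)=(-i)^mt^{m-1}e^{i\lambda_kt}/(m-1)!$ for $t\ge0$. Then $\hat h(\zeta)=(\lambda_k-\zeta)^{-m}$ for $\Im\zeta\le0$. Take $\chi\in C_c^\infty((1,k/3))$ equal to $1$ on $[2,k/4]$, with derivatives bounded independently of $k$. Write $h=h_0+h_1$ with $h_0=\chi h$.

The function $h_1$ vanishes to order $m-1$ at $0$ and is zero on $[2,k/4]$. Its derivatives of order at most $n+1$ are bounded by $Ck^{n+1}2^m/(m-1)!$ on $[0,2]$, and by $Ck^{n+1}t^{m-1}e^{-t}$ on $[k/4,\infty)$. Since $m\sim M\log k$, their $L^1$ norms are $O(k^{-\infty})$. Integration by parts gives
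\begin{equation}\label{eq:h1}
|\hat h_1(\zeta)|\le O(k^{-\infty})(1+|\zeta|)^{-n-1},\qquad\Im\zeta\le0 .
\end{equation}

The domain $D'=\Phi_y(D)$ contains the ball of radius $k-C$ about the origin and is contained in the ball of radius $Ck$. Put $S'=\Phi_y(S)$, and let $\tau_j^2$ be the Dirichlet eigenvalues of $D'\setminus S'$. Then $\tau_j\ge cj^{1/n}/k$ and
\[
T_{(S,0)}(y)=\sum_j\big(\hat h(\tau_j)+\hat h(-\tau_j)\big).
\]
The same holds with $S$ replaced by the empty set. By \eqref{eq:h1},
\[
\Theta_S(y)=2\tr\int h_0(t)\big(\cos(t\sqrt{P_{D'\setminus S'}})\oplus0-\cos(t\sqrt{P_{D'}})\big)dt+O(k^{-\infty}),
\]
where $P_\Omega$ denotes the positive Dirichlet Laplacian on $\Omega$.

Suppose that $S'\subset\{|x|<r_0\}$, and let $0\le t\le k/3$. By finite speed of propagation, the difference of the two propagators vanishes on data supported in $\{|x|\ge r_0+t\}$. Data supported in $\{|x|\le r_0+t\}$ do not reach $\partial D'$ by time $t$. Hence the difference is unchanged when $D'$ is replaced by $\R^n$. By (F2), followed by \eqref{eq:h1} and (F1),
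\[
\Theta_S(y)=\sum_{\zeta\in\Res(S')}\hat h_0(\zeta)+O(k^{-\infty})=\sum_{\zeta\in\Res(S')}(\lambda_k-\zeta)^{-m}+O(k^{-\infty}).
\]
Finally, (F1) gives $\sum|\lambda_k-\zeta|^{-n-1}=O(k^n)$. So the terms with $|\lambda_k-\zeta|\ge1+\alpha$ contribute $O(k^n(1+\alpha)^{-m})$. This bound also absorbs the error $O(k^{-\infty})$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:translate} and \ref{thm:deform}}

Fix $\alpha\in(\gamma,\gamma^*)$. In both settings we shall prove \eqref{eq:quant} for almost every $y$. Applying this to a sequence $\alpha\downarrow\gamma$ then gives \eqref{eq:linear} for all $\alpha>\gamma$, outside a single null set.

From now on $k\in(\pi/d)\N$, and
\begin{equation}\label{eq:M}
M=\frac{6n+2}{\log\frac{1+\alpha}{1+\gamma}},\qquad C_1=6n+1+M\log(2+2\gamma),\qquad\kappa=\frac1{1+C_1}.
\end{equation}
Put $z_k=(i(1+\gamma))^m$. The choice of $M$ gives
\begin{equation}\label{eq:small}
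|z_k|(1+\alpha)^{-m}\le k^{-6n-2}.
\end{equation}

\medskip\noindent
\textbf{Step 1:} We evaluate $z_k\Theta_S(y)$ for a fixed real $y$ in two cases. If $\Phi_y(S)$ has no resonance in the disc $|\zeta-\lambda_k|<1+\alpha$, then Lemma \ref{lem:expansion} and \eqref{eq:small} give
\begin{equation}\label{eq:empty}
z_k\Theta_S(y)=O(k^{-2}).
\end{equation}
By (F4), this is the case for all large $k$ when $\Phi_y(S)$ is non-trapping.

Suppose next that $\Phi_y(S)$ is a union of two disjoint convex bodies with the given $d$ and $\nu_l$. By (F3) and the inequality $\alpha<\gamma^*$, for large $k$ the disc contains exactly one resonance $\zeta$. It satisfies $\lambda_k-\zeta=i(1+\gamma)+O(k^{-1/2})$. Since $m=O(\log k)$, we get
\begin{equation}\label{eq:pair}
z_k\Theta_S(y)=1+O(k^{-1/3}).
\end{equation}

\medskip\noindent
\textbf{Step 2:} We choose $\psi\in\Psi$ and $y_0\in(0,1]$ such that $\cO_y=\Phi_y(\cO)$, and we put $f_k=z_k\Theta_\cO$. We also construct a comparison function $g_k$, holomorphic near $Y$, with the following properties.
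\begin{itemize}
\item[(a)] For large $k$, $|f_k|\le k^{C_1}$ and $|g_k-1|\le k^{C_1}$ on $Y$.
\item[(b)] For each $y\in[0,y_0]$, $g_k(y)=1+O(k^{-1/3})$.
\item[(c)] For each $y\in Y$ with $\Im y>0$, $f_k(y)-g_k(y)\to0$.
\end{itemize}
In both settings $g_k$ will be a finite sum of functions $z_k\Theta_S$, so that (a) follows from Lemma \ref{lem:trace}(i) and \eqref{eq:M}.

\smallskip
\emph{The setting of Theorem \ref{thm:translate}.} It suffices to treat $0<y<y_0:=1$, because we may replace $B_j$ by $B_j+jle$ for any $l\in\N$. Let $\cO=\bigcup B_j$ and $\psi(x)=\phi(x\cdot e)$. Here $\phi$ is smooth and convex, $\phi''$ has compact support, and $\phi'=j$ near the projection of $B_j$. Then $\Phi_y(B_j)=B_j+jye$. Put
\[
g_k=z_k\sum_{j=0}^L\Theta_{B_j}.
\]
Property (b) follows from \eqref{eq:empty} and \eqref{eq:pair}.

Between the projections of $B_{j-1}$ and $B_j$ there is a compact interval on which $\phi''>0$. Let $\varphi$ be the increasing affine function of $x\cdot e$ which maps this interval onto $[0,1]$. It is separating, because $H=\phi''\,e\otimes e$. Put $S=B_0\cup\dots\cup B_{j-1}$. We apply Lemma \ref{lem:trace}(iii) with $w=0$ and with obstacles $\emptyset$, $B_j$, $S$, $S\cup B_j$ in $X_{00}$, $X_{01}$, $X_{10}$, $X_{11}$ respectively. For $\Im y>0$ this gives
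\[
\Theta_{S\cup B_j}(y)=\Theta_S(y)+\Theta_{B_j}(y)+O(k^{-\infty}).
\]
Since $|z_k|$ is bounded by a power of $k$, induction on $j$ proves (c).

\smallskip
\emph{The setting of Theorem \ref{thm:deform}.} Near each endpoint of $\Sigma$, the obstacle $\cO$ coincides with a convex body. To see this, glue the local support function of $\partial\cO$ to that of an osculating ellipsoid, using a cutoff at a small scale $\varepsilon$. This changes the support function of the ellipsoid by $O(\varepsilon)$ in $C^2$, so the curvatures remain positive. The two bodies obtained in this way lie behind the tangent planes at the two endpoints, so they are disjoint. Their union $A$ coincides with $\cO$ in a neighbourhood of $\Sigma$.

Taking a thin ellipsoid around $\Sigma$, we find $\eta>0$ and $\ell(x)=|\Lambda(x-x_0)|$, with $\Lambda$ positive definite, such that $\Sigma\subset\{\ell<1\}$ and $A$ coincides with $\cO$ on $\{\ell<1+4\eta\}$. Let $\psi=\phi(\ell)$. Here $\phi$ is smooth and vanishes on $(-\infty,1]$, while $\phi''>0$ on $(1,\infty)$ and $\phi''=1$ near infinity. With $\sigma=\Lambda(x-x_0)/\ell$ we have
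\[
H=\Lambda\Big(\phi''(\ell)\,\sigma\otimes\sigma+\frac{\phi'(\ell)}{\ell}(I-\sigma\otimes\sigma)\Big)\Lambda .
\]
Thus $\psi\in\Psi$, $\psi$ vanishes near $\Sigma$, and $H\ge cI$ on $\{\ell\ge1+\eta\}$.

Choose $y_0$ so small that $\Phi_y(A)$ consists of two convex bodies for $0\le y\le y_0$. Their bouncing ray is $\Sigma$, with unchanged $d$ and $\nu_l$. So $g_k=z_k\Theta_A$ satisfies (b), by \eqref{eq:pair}.

The function $\varphi=(\ell-1-2\eta)/\eta$ is separating, and $H\ge cI$ on $\{\varphi\ge-1\}$. Let $w=k^{3/2}\one_{\{\varphi<0\}}$. We apply Lemma \ref{lem:trace}(iii) to
\[
X_{00}=(A,0),\quad X_{01}=(\cO,0),\quad X_{10}=(A,w),\quad X_{11}=(\cO,w),
\]
and then Lemma \ref{lem:trace}(ii) with $\rho=1+\alpha$. For $\Im y>0$ this gives
\[
\Theta_\cO(y)-\Theta_A(y)=T_{(\cO,w)}(y)-T_{(A,w)}(y)+O(k^{-\infty})=O\big(k^{6n}(1+\alpha)^{-m}\big).
\]
Property (c) now follows from \eqref{eq:small}.

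\medskip\noindent
\textbf{Step 3:} We show that the sets
\[
E_k=\{y\in[0,y_0]:\ |f_k(y)|\ge1/k\}
\]
occupy a fixed proportion of every short interval. Precisely, let $I\subset[0,y_0]$ be an interval of length $2s$, with $0<s\le b_0$. We claim that
\begin{equation}\label{eq:density}
|E_k\cap I|\ge\frac{\kappa^2}{30}\,|I|\quad\text{for all large }k.
\end{equation}

The closed upper half-disc with diameter $I$ lies in $Y$. Let $y_*$ be the point at height $\kappa s/20$ above the midpoint of $I$, and let $\omega$ be the harmonic measure of the half-disc seen from $y_*$. The semicircle $\Gamma$ has measure
\[
\omega(\Gamma)=\frac4\pi\arctan\frac{\kappa}{20}\le\frac\kappa{10}.
\]
On $I$, the density of $\omega$ is at most the Poisson kernel of the half-plane, hence at most $20/(\pi\kappa s)$.

We first apply the sub-mean inequality to $\log|g_k-1|$. By (a), (b) and Fatou's lemma,
\[
\limsup_{k\to\infty}\frac{\log|g_k(y_*)-1|}{\log k}\le C_1\omega(\Gamma)-\frac13\,\omega(I)\le\frac1{10}-\frac3{10}<0 .
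\]
No uniformity in $y$ is needed in (b) for this. Hence $g_k(y_*)\to1$, and (c) gives $f_k(y_*)\to1$.

We next apply the sub-mean inequality to $\log|f_k|$. With $\omega_k=\omega(\Gamma)+\omega(E_k\cap I)$, it gives
\[
o(1)=\frac{\log|f_k(y_*)|}{\log k}\le C_1\omega_k-(1-\omega_k).
\]
Thus $\omega_k\ge\kappa-o(1)$, and so $\omega(E_k\cap I)\ge\kappa/2$ for large $k$. The bound on the density yields $|E_k\cap I|\ge\pi\kappa^2s/40$, which implies \eqref{eq:density}.

\medskip\noindent
\textbf{Step 4:} We conclude. For a large integer $r$, let $p_r(y)\in[0,1]$ be the proportion of those $k\in(\pi/d)\N\cap[r/4,r/2]$ for which $y\in E_k$. By \eqref{eq:density} and Fatou's lemma,
\[
\int_I\limsup_{r\to\infty}p_r(y)\,dy\ge\limsup_{r\to\infty}\int_Ip_r(y)\,dy\ge\frac{\kappa^2}{30}\,|I|
\]
for every short interval $I\subset[0,y_0]$. By Lebesgue's differentiation theorem, $\limsup_r p_r(y)\ge\kappa^2/30$ for almost every $y\in(0,y_0)$.

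Fix such a $y$. If $k$ is large and $y\in E_k$, then \eqref{eq:empty} cannot hold for $S=\cO$. So $\cO_y$ has a resonance $\zeta$ with $|\zeta-\lambda_k|<1+\alpha$. This resonance satisfies $\Im\zeta>-\alpha$. It also satisfies $|\zeta|<r$ when $k\le r/2$ and $r$ is large. A given resonance arises in this way from at most $1+2(1+\alpha)d/\pi$ values of $k$, while $[r/4,r/2]$ contains at least $dr/(5\pi)$ values of $k$. This proves \eqref{eq:quant} with
\begin{equation}\label{eq:constant}
c_n(\alpha,\gamma,d)=\frac{\kappa^2d}{150\,\big(\pi+2(1+\alpha)d\big)},
\end{equation}
where $\kappa$ is given by \eqref{eq:M}. \hfill$\Box$

\section{Proofs for Section \ref{sec:appl}}\label{sec:proofs2}

We need one more known fact. Resonances, counted with multiplicity, vary continuously under $C^\infty$ perturbations of the boundary (Stefanov \cite{Ste}). Since $N_\cO(\alpha,r)$ counts resonances in a bounded open set, it is a lower semicontinuous function of $\cO$.

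\subsection{Proof of Corollary \ref{cor:three}}

It suffices to treat one fixed $\alpha>\gamma$. By lower semicontinuity, the set $\mathcal B$ of admissible vectors $x$ for which \eqref{eq:linear} fails is a Borel set. For a unit vector $e$, consider the open half-space
\[
V_e=\Big\{x\in\R^n:\ \max_{z\in K_1\cup K_2}z\cdot e<\min_{z\in K_3+x}z\cdot e\Big\}.
\]
Two disjoint compact convex sets are strictly separated by a hyperplane. So the admissible vectors are covered by the sets $V_e$, with $e$ in a countable dense subset of the sphere.

For $x\in V_e$, apply Theorem \ref{thm:translate} to $B_0=K_1\cup K_2$ and $B_1=K_3+x$. It shows that $x+ye\notin\mathcal B$ for almost every $y>0$. Hence $\mathcal B\cap V_e$ meets every line parallel to $e$ in a null set. By Fubini's theorem, $\mathcal B$ has measure zero. \hfill$\Box$

\subsection{Proof of Corollary \ref{cor:generic}}

Fix indices $i\ne j$ and positive rational numbers $\alpha$ and $c_0$. Let $\mathcal U\subset\mathcal X_L$ be the set of configurations in which the shortest segment from $K_i$ to $K_j$ misses the other bodies and satisfies
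\[
\gamma<\alpha<\gamma^*,\qquad c_n(\alpha,\gamma,d)>c_0 .
\]
This set is open. By lower semicontinuity,
\[
\mathcal G=\bigcap_{r_0\in\N}\ \bigcup_{r>r_0}\{\cO\in\mathcal X_L:\ N_\cO(\alpha,r)>c_0r\}
\]
is a $G_\delta$ set.

Let $\cO\in\mathcal U$. The obstacles $\cO_y$ of Theorem \ref{thm:deform} belong to $\mathcal X_L$ for small $y$ and tend to $\cO$ as $y\to0$. They belong to $\mathcal G$ for almost every small $y$. So $\mathcal G$ is dense in $\mathcal U$, and $\mathcal U\setminus\mathcal G$ is meagre.

Remove these countably many meagre sets, one for each choice of $(i,j,\alpha,c_0)$. Every remaining configuration satisfies \eqref{eq:linear} for each of its bouncing rays and each rational $\alpha\in(\gamma,\gamma^*)$. Since $N_\cO(\alpha,r)$ is nondecreasing in $\alpha$, it satisfies \eqref{eq:linear} for every $\alpha>\gamma_{\min}$. \hfill$\Box$

\end{document}
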